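\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\br}{\bar\rho}
\newcommand{\bu}{\bar u}
\newcommand{\bn}{\bar\nu}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{Multidimensional stability of viscous shock profiles of arbitrary amplitude in potential flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using an energy identity for the Lagrangian displacement, we show that every planar viscous shock of compressible potential flow is spectrally and nonlinearly stable in every space dimension. There is no restriction on the Mach number. The pressure may be any increasing convex function of the density, in particular a $\gamma$-law with any $\gamma\ge1$, and the kinematic viscosity any positive function of the density. Spectral stability holds also for rotational perturbations. The same identity shows that every smooth curved compressive shock front of potential flow, of any strength, is a vanishing viscosity limit. No Evans function hypothesis or numerical computation is used. The mechanism is concavity of the velocity potential jointly in space and time. The corresponding question for the momentum-conserving Navier--Stokes equations is not settled here.
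\end{abstract}

\section{Introduction}

We consider a barotropic gas in $d$ space dimensions governed by
\begin{equation}\label{full}
\begin{aligned}
\rho_t+\dv(\rho u)&=0,\\
u_t+u\cdot\nabla u+\nabla h(\rho)&=\delta\nabla\big(\nu(\rho)\dv u\big)+\delta\mu(\Delta u-\nabla\dv u).
\end{aligned}
\end{equation}
Here $\rho$ is density, $u$ is velocity, $h'=p'/\rho$ defines the enthalpy, $c^2=p'$, and $\delta,\mu>0$ are constants. Throughout, $p$ and $\nu$ are smooth on $(0,\infty)$, with
\begin{equation}\label{law}
p'>0,\qquad p''\ge0,\qquad \nu>0 .
\end{equation}
This includes $p=a_0\rho^\gamma$ for all $\gamma\ge1$. When $\nu\equiv\mu$, the viscous term is $\delta\mu\Delta u$, that of a constant kinematic viscosity. Irrotational solutions $u=\nabla\Phi$ satisfy the equations of \emph{viscous potential flow},
\begin{equation}\label{pot}
\rho_t+\dv(\rho\nabla\Phi)=0,\qquad
\Phi_t+\tfrac12|\nabla\Phi|^2+h(\rho)=\delta\nu(\rho)\Delta\Phi .
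\end{equation}
For $\delta=0$ this is the standard model of transonic aerodynamics. Its shocks conserve mass and the Bernoulli function, and agree with Euler shocks up to third order in the strength. Their inviscid theory goes back to Majda and Thomann \cite{MT}; see \cite{GR} for a recent global result.

The question of interest is whether viscous shocks in gas dynamics are stable \emph{independently of their amplitude}. For the one-dimensional isentropic Navier--Stokes equations, Matsumura and Nishihara \cite{MN} obtained a range of amplitudes that becomes unbounded as $\gamma\to1$. Intermediate Mach numbers were studied numerically in \cite{BHRZ}. Humpherys, Lafitte and Zumbrun \cite{HLaZ} proved stability in the high-Mach number limit, and named the multidimensional problem and the small-viscosity limit among the next goals. He and Huang \cite{HH} later treated all one-dimensional isentropic shocks by an energy estimate. Humpherys \cite{Hu} has recently treated strong one-dimensional shocks with heat conduction.

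Less is known in several dimensions. Nonlinear stability \cite{Z,Ng} and the vanishing viscosity limit for curved fronts \cite{GMWZ1,GMWZ2} have been reduced to a condition on the Evans function. Analytical proofs of stability concern weak shocks. These include Freist\"uhler--Szmolyan \cite{FS} for artificial viscosity, and Wang--Wang \cite{WW}, Huang--Xu \cite{HX} and Li--Li--Li--Yang \cite{LLLY} for the Navier--Stokes equations. For strong Navier--Stokes shocks there is the numerical study of Humpherys, Lyng and Zumbrun \cite{HLyZ}.

In this paper we settle the multidimensional question for \eqref{pot} at all amplitudes and for all laws \eqref{law}. We prove spectral stability, nonlinear stability in $\R^d$, and convergence of viscous solutions to curved shocks of any strength. We stress that \eqref{full} is not the Navier--Stokes system. Its viscous term does not conserve momentum, and its shocks do not generate vorticity. The proof depends on the second property.

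The one-dimensional arguments of \cite{MN,Go,HH} rest on integrating the perturbation in $x$. We replace the integrated variable by the Lagrangian displacement $X$ of the fluid particles, a classical unknown in ideal fluid stability \cite{FR}. We pair it with a scalar $\theta$ obtained from the potential of the effective velocity of Shelukhin and Bresch--Desjardins \cite{Sh,BD}. The effective velocity is also the key to \cite{HH}. An $\dot H^{-1}$ estimate of another kind is used for weak shocks in \cite{HX}.

The new point is an exact identity for a weighted $L^2$ norm of $(X,\theta)$, valid about an arbitrary background flow. Its dissipation consists of squares and of the Hessian of the background potential in $(t,x)$. A shock layer has a concave potential whatever its amplitude, so every term has the right sign.

\section{Preliminaries}

The rescaling $(t,x,\Phi)\to(t,x,\Phi)/\delta$ reduces \eqref{full} and \eqref{pot} to $\delta=1$. We take $\delta=1$ except in Theorems \ref{thmA} and \ref{thmD}. We write $\|\cdot\|$ for the $L^2$ norm, and fix an integer $s>d/2+1$.

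\subsection{Profile equation}

After a Galilean change of coordinates, a planar shock profile is a steady solution
\[
\br=m/\tau,\qquad \bu=\tau(x_1)e_1,\qquad \bar\Phi=-Bt+\int^{x_1}\tau ,
\]
with $m>0$ and
\begin{equation}\label{profeq}
\nu(m/\tau)\,\tau'=b(\tau)-B,\qquad b(\tau):=\tfrac12\tau^2+h(m/\tau).
\end{equation}
We have $b'=\tau-c^2/\tau$ and $b''=1+(c^2+\rho p'')/\tau^2>0$. Also $b\to\infty$ as $\tau\to0$ and as $\tau\to\infty$.

Hence every supersonic state $(\rho_-,\tau_-)$, $\tau_->c_-$, determines a unique $\tau_+\in(0,\tau_-)$ with $b(\tau_+)=b(\tau_-)=B$, where $m=\rho_-\tau_-$. It satisfies $\tau_+<c_+$. Equation \eqref{profeq} has a solution with $\tau'<0$, unique up to translation, converging exponentially to $\tau_\pm$ as $x_1\to\pm\infty$. The Mach number $\tau_-/c_-$ is arbitrary in $(1,\infty)$.

\subsection{Eigenvalue equations}

Linearize \eqref{full} about the profile, and seek solutions $e^{\lambda t+i\xi\cdot x'}(\vr,v)(x_1)$, where $x'=(x_2,\dots,x_d)$. With $\nabla=(\partial_1,i\xi)$ and $\bn=\nu(\br)$, we obtain
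\begin{equation}\label{eig}
\begin{aligned}
\lambda\vr+(\tau\vr)'+\dv(\br v)&=0,\\
\lambda v+\tau v'+\tau'v_1e_1+\nabla(a\vr)&=\nabla(\bn\dv v)+\mu(\Delta v-\nabla\dv v),
\end{aligned}
\end{equation}
where $a=h'(\br)-\nu'(\br)\tau'$.

At an endstate, a plane wave with real wave vector $k\neq0$ has $\Lambda=\lambda+i\tau_\pm k_1$ satisfying $\Lambda=-\mu|k|^2$ or $\Lambda^2+\nu_\pm|k|^2\Lambda+c_\pm^2|k|^2=0$. In both cases $\Re\lambda<0$. For $k=0$ we get $\lambda=0$. So if $\Re\lambda\ge0$ and $(\lambda,\xi)\ne0$, the limiting ODE of \eqref{eig} have no imaginary exponents. Solutions in $H^1\times H^2$ then decay exponentially, with their derivatives. Nontrivial such solutions correspond to the zeros of the Evans function.

\subsection{Perturbation equations}\label{pertsec}

Let $\Omega$ be $\R^d$ or a torus of period at least $1$. A \emph{background} is a smooth pair $(\br,\bar\Phi)$, with $\bu=\nabla\bar\Phi$, such that
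\begin{equation}\label{back}
\br_t+\dv(\br\bu)=0,\qquad \bar\Phi_t+\tfrac12|\bu|^2+h(\br)-\bn\dv\bu=r .
\end{equation}
The function $r$ is the residual. We set $c^2=p'(\br)$ and
\begin{equation}\label{defs}
D=\partial_t+\bu\cdot\nabla,\qquad \eps=-\dv\bu,\qquad H=h(\br)+\bn\eps,\qquad n=\frac1{c^2+\bn\eps}.
\end{equation}
If $(\rho,\Phi)=(\br+\vr,\bar\Phi+\phi)$ solves \eqref{pot}, then
\begin{equation}\label{pert}
\vr_t+\dv(\vr\bu)+\dv(\rho\nabla\phi)=0,\qquad
D\phi-\bn\Delta\phi+a\vr=q-r ,
\end{equation}
where
\[
a=h'(\br)+\nu'(\br)\eps,\qquad q=-\tfrac12|\nabla\phi|^2+(\nu(\rho)-\bn)\Delta\phi+O(\vr^2).
\]

We shall also use the effective potential. Let $N'=\nu/\rho$. The mass equation gives $(\partial_t+u\cdot\nabla)N(\rho)=-\nu\Delta\Phi$, and therefore
\[
(\partial_t+u\cdot\nabla)\big(\Phi+N(\rho)\big)=\tfrac12|u|^2-h(\rho).
\]
Subtracting the same relation for the background, we find that $\zeta:=\phi+N(\rho)-N(\br)$ satisfies
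\begin{equation}\label{zeta}
\zeta_t+u\cdot\nabla\zeta+h(\rho)-h(\br)=-\nabla\phi\cdot\nabla N(\br)+\tfrac12|\nabla\phi|^2-r .
\end{equation}
In the unknowns $(\phi,\zeta)$, system \eqref{pert} is a scalar parabolic equation coupled to a transport equation, and $\zeta$ enters the former without derivatives. The standard iteration gives, for small data in $H^s\times H^s$, a unique local solution with $\vr,\phi\in C_tH^s$ and $\nabla\phi\in L^2_tH^s$. It continues as long as its $H^s$ norm stays small.

\section{Description of the main results}

\subsection{Concavity and contraction}

Let $(\vr,\phi)$ solve the linearization of \eqref{pot} about a smooth solution $(\br,\bar\Phi)$ with bounded derivatives. Let $X$ solve
\[
DX-X\cdot\nabla\bu=\nabla\phi,\qquad \vr=-\dv(\br X)\quad\text{at }t=0 ,
\]
and put
\[
\theta=\delta\bn\dv X-\phi,\qquad
E=\frac12\int_\Omega\Big(|X|^2+\frac{\theta^2}{c^2-\delta\bn\dv\bu}\Big)dx .
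\]

\begin{theorem}\label{thmA}
Suppose that $K^{-1}\le\br\le K$, $|\bu|\le K$, and $\nabla^2_{t,x}\bar\Phi\le\kappa I$ for some $\kappa\ge0$. There is $C=C(K,d,p,\nu)$ such that, if $\delta\kappa\le1/C$, then
\[
E(t)\le e^{C\kappa t}E(0).
\]
In particular, $E$ is nonincreasing if $\bar\Phi$ is concave in $(t,x)$.
\end{theorem}

The constant depends neither on the viscosity $\delta$ nor on any lower bound for the Hessian.

\subsection{Planar shocks}

\begin{theorem}\label{thmB}
Assume \eqref{law}. For every shock profile, system \eqref{eig} has no nontrivial solution in $H^1\times H^2$ with $\Re\lambda\ge0$, $\xi\in\R^{d-1}$ and $(\lambda,\xi)\ne0$.
\end{theorem}

\begin{theorem}\label{thmC}
Assume \eqref{law}, and let $(\br,\bar\Phi)$ be any shock profile in $\R^d$. There are $\eta,C>0$ such that, whenever
\[
\eta_0:=\|\rho_0-\br\|_{H^s\cap\dot H^{-1}}+\|\Phi_0-\bar\Phi(0)\|_{H^s}\le\eta ,
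\]
system \eqref{pot} has a unique global solution with data $(\rho_0,\Phi_0)$. It satisfies
\[
\sup_{t\ge0}\|(\rho-\br,\Phi-\bar\Phi)\|_{H^s}^2+\int_0^\infty\|(\rho-\br,u-\bu)\|_{H^s}^2\,dt\le C\eta_0^2 ,
\]
and $(\rho-\br,u-\bu)\to0$ in $L^2\cap L^\infty$ as $t\to\infty$.
\end{theorem}

For $d\ge3$ we have $L^1\cap L^2\subset\dot H^{-1}$. Thus all small, smooth, compactly supported perturbations of $(\rho,\Phi)$ are covered, with no condition on their mass. For $d\le2$, those of zero total mass are covered.

\subsection{Curved shocks}

Let $\Sigma\subset[-1,T]\times\T^d$ be a smooth compact hypersurface, transversal to the time slices, that separates two regions $\mathcal O_\pm$. Let $\ell(t,x)$ be the signed distance from $x$ to $\Sigma_t$, positive in $\mathcal O_+$.

A \emph{compressive shock solution} is a pair $(\rho^0,\Phi^0)$, with $\rho^0>0$, which is smooth up to $\Sigma$ on each side and solves \eqref{pot} there with $\delta=0$. With $\tau=\ell_t+\nabla\Phi^0\cdot\nabla\ell$ and $[f]=f_+-f_-$, it is required to satisfy
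\begin{equation}\label{RH}
[\Phi^0]=0,\qquad[\rho^0\tau]=0,\qquad\tau_->\tau_+>0\qquad\text{on }\Sigma .
\end{equation}
Such solutions are constructed locally in time in \cite{MT}. The front may have several components.

\begin{theorem}\label{thmD}
Assume \eqref{law}. For every compressive shock solution there are $\delta_0,C>0$ such that, for $0<\delta\le\delta_0$, system \eqref{pot} has a classical solution $(\rho^\delta,\Phi^\delta)$ on $[0,T]\times\T^d$ with
\[
|\rho^\delta-\rho^0|+|\nabla\Phi^\delta-\nabla\Phi^0|\le C\big(\delta+e^{-|\ell|/C\delta}\big).
\]
\end{theorem}

Neither the strength of the shock nor the time $T$ is assumed small. In contrast to \cite{GMWZ1,GMWZ2}, there is no spectral hypothesis.

\section{Displacement analysis}

We now derive the identity on which all four theorems rest. The setting is that of Section \ref{pertsec}, and we assume $c^2+\bn\eps>0$.

\subsection{The displacement equations}

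Choose $X_0\in H^1$ with $\vr(0)=-\dv(\br X_0)$. Define $X$ by the linear transport equation
\begin{equation}\label{X}
DX-X\cdot\nabla\bu=\nabla\phi+F,\qquad F:=\frac{\vr}{\br}\nabla\phi,\qquad X(0)=X_0,
\end{equation}
and put
\begin{equation}\label{theta}
e=\dv X,\qquad\theta=\bn e-\phi,\qquad\vt=n\theta .
\end{equation}

\begin{lemma}\label{lemX}
We have $\vr=-\dv(\br X)$ for all $t$, and
\begin{equation}\label{thetaeq}
D\theta=-c^2e-X\cdot\nabla H+G,\qquad G:=\bn\dv F-q+r .
\end{equation}
\end{lemma}

\begin{proof}
Since $D\br=\br\eps$, the field $Y=\br X$ satisfies
\[
\partial_tY_i+\bu_i\dv Y+\partial_j(Y_i\bu_j-\bu_iY_j)=\rho\,\partial_i\phi .
\]
Take the divergence and add the first equation of \eqref{pert}. The antisymmetric term drops out, so $f=\vr+\dv Y$ solves $f_t+\dv(f\bu)=0$. Hence $f=0$.

The divergence of \eqref{X} is $De=\Delta\phi+\dv F-X\cdot\nabla\eps$. Also $D\bn=\br\nu'(\br)\eps$. Using the second equation of \eqref{pert}, we get
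\[
D\theta=\br\nu'(\br)\eps e-\bn X\cdot\nabla\eps+a\vr+G .
\]
Substituting $\vr=-\br e-X\cdot\nabla\br$ gives
\begin{equation}\label{arho}
a\vr=-\big(c^2+\br\nu'(\br)\eps\big)e-X\cdot\nabla h(\br)-\eps X\cdot\nabla\bn ,
\end{equation}
and \eqref{thetaeq} follows.
\end{proof}

The lemma shows that $X,e,\theta\in C_tH^1$, with time derivatives in $L^2_{t,x}$ locally in time. This justifies the integrations by parts below.

\subsection{The energy identity}

\begin{proposition}\label{ident}
Let $E=\frac12\int(|X|^2+n\theta^2)$. Then
\begin{equation}\label{energy}
\frac{dE}{dt}+\int Q=\int(X\cdot F+\vt G),
\end{equation}
where
\begin{equation}\label{Q}
\begin{aligned}
2Q={}&\bn e^2+\bn(e-\eps\vt)^2+\eps\big(|X|^2+\br p''(\br)\vt^2\big)-\nabla^2\bar\Phi(X,X)+\mathcal H,\\
\mathcal H:={}&\vt^2DH+2\vt X\cdot\nabla H-\nabla^2\bar\Phi(X,X).
\end{aligned}
\end{equation}
If $r=0$, then
\begin{equation}\label{hess}
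\mathcal H=-\nabla_{t,x}^2\bar\Phi(\Xi,\Xi),\qquad\Xi=(\vt,\,X+\vt\bu).
\end{equation}
\end{proposition}

\begin{proof}
Multiply \eqref{X} by $X$, and use $\int X\cdot\nabla\phi=-\int e(\bn e-\theta)$. This gives
\[
\frac12\frac d{dt}\int|X|^2=\int\Big(-\frac\eps2|X|^2+\nabla^2\bar\Phi(X,X)-\bn e^2+e\theta+X\cdot F\Big).
\]
Next, $1/n=c^2+H-h(\br)$, so $D(1/n)=\br p''\eps+DH-c^2\eps$. Hence
\[
n_t+\dv(n\bu)=Dn-n\eps=-n^2\big(DH+\br p''\eps+\bn\eps^2\big).
\]
Multiplying \eqref{thetaeq} by $n\theta$, we obtain
\[
\frac12\frac d{dt}\int n\theta^2=\int\Big(-nc^2e\theta-\vt X\cdot\nabla H-\frac{\vt^2}2\big(DH+\br p''\eps+\bn\eps^2\big)+\vt G\Big).
\]
Add the two relations. Since $(1-nc^2)e\theta=\bn\eps e\vt$, the terms containing $\bn$ combine to
\[
-\bn\big(e^2-\eps e\vt+\tfrac12\eps^2\vt^2\big)=-\tfrac12\bn\big(e^2+(e-\eps\vt)^2\big).
\]
This proves \eqref{energy} and \eqref{Q}.

If $r=0$, then $H=-\bar\Phi_t-\frac12|\nabla\bar\Phi|^2$ by \eqref{back}. Therefore
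\[
\nabla H=-\nabla\bar\Phi_t-(\nabla^2\bar\Phi)\bu,\qquad
DH=-\bar\Phi_{tt}-2\bu\cdot\nabla\bar\Phi_t-\nabla^2\bar\Phi(\bu,\bu),
\]
which gives \eqref{hess}.
\end{proof}

For a planar profile we have $\eps=-\tau'>0$ and $H=B-\tau^2/2$. Thus $\nabla H=\tau\eps e_1$ and $DH=\tau^2\eps$, and \eqref{Q} becomes a sum of squares:
\begin{equation}\label{Qplanar}
2Q=\bn e^2+\bn(e-\eps\vt)^2+\eps\Big(|X|^2+X_1^2+(X_1+\tau\vt)^2+\br p''\vt^2\Big).
\end{equation}
Since $\tau\ge\tau_+>0$, this controls $e^2+\eps(|X|^2+\theta^2)$ at every amplitude.

\subsection{The nonlinear estimate}

To treat planar and curved shocks together, we consider backgrounds with the following properties, for some $K\ge1$ and $\kappa\in[0,1]$.

\begin{itemize}
\item[(H1)] $\br$ and $n$ lie in $[K^{-1},K]$. The functions $\br,\bu$ and their derivatives up to order $s+3$ are bounded by $K$.
\item[(H2)] $\eps\ge-K\kappa$, and $|\nabla\br|+|\nabla\bu|+|\nabla H|\le K(|\eps|+\kappa)$.
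\item[(H3)] As a quadratic form in $(e,X,\theta)$,
\[
Q\ge K^{-1}\big(e^2+|\eps|(|X|^2+\theta^2)\big)-K\kappa(|X|^2+\theta^2).
\]
\end{itemize}
By \eqref{Qplanar}, every planar profile satisfies (H1)--(H3) with $\kappa=0$ and $r=0$. Put
\[
\mathcal N=\|X\|^2+\|\vr\|_{H^s}^2+\|\phi\|_{H^s}^2,\qquad
\cD=\|\vr\|_{H^s}^2+\|\nabla\phi\|_{H^s}^2 .
\]

\begin{proposition}\label{nonlin}
Assume (H1)--(H3). There are constants $\eta_1,c_0,C>0$, depending only on $K,s,d,p,\nu$, and a functional $\cE$ with $C^{-1}\mathcal N\le\cE\le C\mathcal N$, such that
\begin{equation}\label{main}
\frac{d\cE}{dt}+c_0\cD\le C\kappa\cE+C\cE^{1/2}\|r\|_{H^s}
\end{equation}
as long as $\mathcal N\le\eta_1$.
\end{proposition}

\begin{proof}
Write
\[
\cD_0=\int\big(e^2+|\eps|(|X|^2+\theta^2)\big),\qquad
\mathcal R=\kappa\mathcal N+\mathcal N^{1/2}\big(\cD+\|r\|_{H^s}\big).
\]
The relation $\vr=-\br e-X\cdot\nabla\br$ and (H2) give
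\begin{equation}\label{rhobd}
\|\theta\|^2\le C\mathcal N,\qquad\|\vr\|^2\le C(\cD_0+\kappa\mathcal N).
\end{equation}
Since $F$ and $q$ are quadratic, $\|F\|_{H^1}+\|q\|\le C\cD$. Thus \eqref{energy} and (H3) yield
\begin{equation}\label{e1}
\frac{dE}{dt}+K^{-1}\cD_0\le C\mathcal R .
\end{equation}

To recover dissipation for the velocity, multiply the second equation of \eqref{pert} by $\phi$ and \eqref{thetaeq} by $\theta$, and subtract. We obtain
\[
\begin{aligned}
\frac12\frac d{dt}\big(\|\phi\|^2-\|\theta\|^2\big)+\int\bn|\nabla\phi|^2
=\int\Big(&-a\vr\phi+c^2e\theta+\frac\eps2(\theta^2-\phi^2)-\phi\nabla\bn\cdot\nabla\phi\\
&+\theta X\cdot\nabla H+(q-r)\phi-G\theta\Big).
\end{aligned}
\]
By \eqref{arho}, (H2) and $\phi+\theta=\bn e$,
\[
-a\vr\phi+c^2e\theta=c^2\bn e^2+O\big((|\eps|+\kappa)(|e|+|X|)|\phi|\big).
\]
The remaining linear terms all carry a factor $O(|\eps|+\kappa)$, and $|\phi|\le C(|e|+|\theta|)$. Hence
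\begin{equation}\label{e2}
\frac d{dt}\big(\|\phi\|^2-\|\theta\|^2\big)+\int\bn|\nabla\phi|^2\le C\cD_0+C\mathcal R .
\end{equation}
Let $E_0=E+\beta_0(\|\phi\|^2-\|\theta\|^2)$, with $\beta_0>0$ small. Then $E_0$ is equivalent to $\|(X,\theta,\phi)\|^2$, and so to $\|(X,\vr,\phi)\|^2$. By \eqref{rhobd}--\eqref{e2},
\begin{equation}\label{low}
\frac{dE_0}{dt}+c_0\big(\|\vr\|^2+\|\nabla\phi\|^2\big)\le C\mathcal R .
\end{equation}

Lemma \ref{high} in Appendix \ref{appA} provides a functional $E_s$, equivalent to $\|\nabla^s\phi\|^2+\|\nabla^s\zeta\|^2$, such that
\begin{equation}\label{highest}
\frac{dE_s}{dt}+c_0\cD\le C\big(\|\vr\|^2+\|\nabla\phi\|^2\big)+C\mathcal R .
\end{equation}
Take $\cE=LE_0+E_s$ with $L$ large. It is equivalent to $\mathcal N$, because $\zeta-\phi=N(\rho)-N(\br)$ and $\vr$ have equivalent $H^s$ norms when these are small. For $\eta_1$ small, the term $\mathcal N^{1/2}\cD$ in $\mathcal R$ is absorbed, and \eqref{main} follows.
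\end{proof}

\section{Proof of the main theorems}

\subsection{Linear estimates}

\begin{proof}[Proof of Theorem \ref{thmA}]
Lemma \ref{lemX} and Proposition \ref{ident} hold for the linearized equations, with $F=G=r=0$ and $\nu$ replaced by $\delta\nu$. The hypothesis gives $\eps\ge-d\kappa$, so that $c^2+\delta\bn\eps\ge c^2/2$ when $\delta\kappa$ is small. In particular $\vt^2\le Cn\theta^2$. By \eqref{Q}, \eqref{hess} and $p''\ge0$,
\[
Q\ge-C\kappa(|X|^2+\vt^2).
\]
Thus $dE/dt\le C\kappa E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We first show that an eigenfunction is irrotational. For $j\ge2$, the function $\omega=v_j'-i\xi_jv_1$ satisfies
\[
\lambda\omega+(\tau\omega)'=\mu(\omega''-|\xi|^2\omega).
\]
Since $\lambda+\mu|\xi|^2\ne0$, integration gives $\int\omega=0$. So $W=\int_{-\infty}^{x_1}\omega$ decays exponentially and solves $\lambda W+\tau W'=\mu(W''-|\xi|^2W)$. Multiplying by $\overline W$ and taking real parts,
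\[
\int\Big(\big(\Re\lambda+\mu|\xi|^2+\tfrac12\eps\big)|W|^2+\mu|W'|^2\Big)=0 .
\]
Therefore $\omega=0$.

If $\xi\ne0$, this implies $\int v_1=0$. If $\xi=0$, the same follows from $\lambda\ne0$ and the divergence form of the equation for $v_1$. Hence $v=\nabla\phi$, where $\phi=\int_{-\infty}^{x_1}v_1$ decays exponentially. The pair $(\vr,\phi)$ solves the linearization of \eqref{pert}, with $D=\lambda+\tau\partial_1$.

Define $X$ by integrating $DX+\eps X_1e_1=\nabla\phi$ from $x_1=-\infty$. Since $\Re\lambda\ge0$ and $\tau\geq\tau_+>0$, this solution decays exponentially at $-\infty$ and is bounded at $+\infty$. As in Lemma \ref{lemX}, $f=\vr+\dv(\br X)$ solves $\lambda f+(\tau f)'=0$. Thus $|\tau f|$ is nonincreasing, and it tends to zero at $-\infty$. So $f=0$. It follows that $e$ and $\theta$ decay exponentially at both ends, and that \eqref{thetaeq} holds with $G=0$.

Repeat the proof of Proposition \ref{ident} on $(-\infty,R)$, multiplying by complex conjugates and taking real parts. This gives
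\[
\Re\lambda\int_{-\infty}^R\big(|X|^2+n|\theta|^2\big)+\int_{-\infty}^RQ+\tfrac12\tau|X|^2(R)=o(1)\qquad\text{as }R\to\infty,
\]
where $Q$ is \eqref{Qplanar} with squares replaced by squared moduli. Each term on the left is nonnegative, so $Q\equiv0$. Hence $X=\theta=0$, and so $\vr=\phi=0$.
\end{proof}

\subsection{Nonlinear stability}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $X_0=-\br^{-1}\nabla\Delta^{-1}(\rho_0-\br)$, so that $\mathcal N(0)\le C\eta_0^2$. Proposition \ref{nonlin} applies with $\kappa=r=0$, and gives
\[
\cE(t)+c_0\int_0^t\cD\le\cE(0)
\]
as long as $\mathcal N\le\eta_1$. For $\eta$ small this bound prevents $\mathcal N$ from reaching $\eta_1$. The solution is therefore global and satisfies the stated estimate.

The function $\|\vr\|^2+\|\nabla\phi\|^2$ is integrable in time. Its derivative is bounded, because $\vr_t$, $\phi_t$ and $\Delta\phi$ are bounded in $L^2$. So it tends to zero. Convergence in $L^\infty$ follows by interpolation, since $s-1>d/2$.
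\end{proof}

\subsection{The small-viscosity limit}

We use the following lemma, proved in Appendix \ref{appB}. In it, a tilde denotes rescaling to unit viscosity, so that the torus has period $1/\delta$ and the time interval is $[0,T/\delta]$.

\begin{lemma}\label{approx}
Given a compressive shock solution, there are $K,C$ and, for small $\delta$, smooth functions $(\rho^a,\Phi^a)$ on $[0,T]\times\T^d$ such that:
\begin{itemize}
\item[(i)] $|\rho^a-\rho^0|+|\nabla\Phi^a-\nabla\Phi^0|\le C(\delta+e^{-|\ell|/C\delta})$;
\item[(ii)] $(\tilde\rho^a,\tilde\Phi^a)$ is a background satisfying (H1)--(H3) with $\kappa=\delta$, and $\sup_t\|r\|_{H^s}\le C\delta^3$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmD}]
Take $s>d/2+3$. Solve the rescaled equations with the same initial data as $(\tilde\rho^a,\tilde\Phi^a)$, and take $X_0=0$. By \eqref{main},
\[
\frac{d\cE}{dt}\le C\delta\cE+C\delta^3\cE^{1/2},\qquad\cE(0)=0 .
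\]
Hence $\cE^{1/2}\le Ce^{CT}\delta^2$ for $t\le T/\delta$. For small $\delta$ this keeps $\mathcal N$ below $\eta_1$, so the solution exists on the whole interval. Sobolev embedding gives $|\vr|+|\nabla\phi|\le C\delta^2$. Density and velocity are unchanged by the rescaling, so (i) completes the proof.
\end{proof}

\section{Discussion and open problems}

Theorem \ref{thmA} identifies a reason for unconditional stability that makes no reference to planar geometry or to traveling waves. The condition $\nabla^2_{t,x}\Phi\le\kappa I$ is the space-time form of the Oleinik, or semiconcavity, entropy condition for scalar equations. The theorem applies to any viscous solution satisfying it, including solutions in which shocks interact. It would be very interesting to prove that such a bound propagates uniformly in $\delta$. That would be a step toward the large-variation theory envisaged in \cite{HLaZ}.

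We have not treated nonlinear rotational perturbations of \eqref{full}, nor rates of decay.

The main open problem remains the Navier--Stokes system itself. There the viscous force per unit mass contains $\rho^{-1}\nabla\dv u$, which is not a gradient, and a corrugated shock produces vorticity. The velocity perturbation is then no longer of the form $\nabla\phi$, and \eqref{energy} acquires terms whose sign we cannot control at large amplitude. The numerical results of \cite{HLyZ} suggest that stability persists for ideal gases, but the present argument does not prove this.

\appendix

\section{Higher-order estimates}\label{appA}

The following is a damping estimate of the type used in \cite{MZ,Z}, with a weight decreasing along the flow as in \cite{Go}.

\begin{lemma}\label{high}
Assume (H1)--(H2), and that $\mathcal N$ is small. For suitable constants $M,L_1$, the functional
\[
E_s=\sum_{|\alpha|=s}\Big(L_1\|\partial^\alpha\phi\|^2+\int\br^{-M}|\partial^\alpha\zeta|^2\Big)
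\]
satisfies \eqref{highest}.
\end{lemma}

\begin{proof}
Let $\cD_{s-1}=\|\vr\|^2_{H^{s-1}}+\|\nabla\phi\|^2_{H^{s-1}}$. Apply $\partial^\alpha$, $|\alpha|=s$, to the second equation of \eqref{pert} and multiply by $\partial^\alpha\phi$. In the terms with $a\vr$ and $q$, move one derivative onto $\partial^\alpha\phi$. Since $H^{s-1}$ is an algebra, $\|q\|_{H^{s-1}}\le C\mathcal N^{1/2}\cD^{1/2}$. Young's inequality then gives
\begin{equation}\label{h1}
\frac d{dt}\sum_\alpha\|\partial^\alpha\phi\|^2+c_0\|\nabla^{s+1}\phi\|^2\le C\cD_{s-1}+C\mathcal R .
\end{equation}

Next apply $\partial^\alpha$ to \eqref{zeta} and multiply by $A\partial^\alpha\zeta$, where $A=\br^{-M}$. We consider the terms in turn.

\emph{Transport.} Since $A_t+\dv(A\bu)=-(M+1)\eps A$, transport by $\bu$ contributes $\frac12(M+1)\int\eps A|\partial^\alpha\zeta|^2$ to the left side. The commutator $[\partial^\alpha,\bu\cdot\nabla]\zeta$ has a leading part bounded by $C|\nabla\bu||\nabla^s\zeta|$, with $C$ independent of $M$. The rest of it is $O(\cD_{s-1}^{1/2})$ in $L^2$. By (H2), for $M$ large the first contribution absorbs the leading part, up to an error $C\kappa\mathcal N$. We fix such an $M$.

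\emph{Damping.} We have $h(\rho)-h(\br)=(c^2/\bn)(\zeta-\phi)+O(\vr^2)$. The linear part contributes $\int A(c^2/\bn)|\partial^\alpha\zeta|^2$ to the left side, with an error at most $C\cD_{s-1}^{1/2}\|\nabla^s\zeta\|$.

\emph{Forcing.} The term $\nabla\phi\cdot\nabla N(\br)$ contributes at most $C\|\nabla\phi\|_{H^s}\|\nabla^s\zeta\|$. The residual contributes at most $C\mathcal N^{1/2}\|r\|_{H^s}$.

\emph{Nonlinear terms.} These are $\nabla\phi\cdot\nabla\zeta$, $|\nabla\phi|^2$ and $O(\vr^2)$. In the first, integrate by parts in $\nabla\phi\cdot\nabla\partial^\alpha\zeta$ and use
\[
\|[\partial^\alpha,\nabla\phi\cdot\nabla]\zeta\|\le C\|\nabla\phi\|_{H^s}\|\zeta\|_{H^s}.
\]
With the Moser inequalities and $\|\nabla^s\zeta\|\le C\min(\mathcal N,\cD)^{1/2}$, all three contribute at most $C\mathcal N^{1/2}\cD$.

Altogether,
\begin{equation}\label{h2}
\frac d{dt}\sum_\alpha\int A|\partial^\alpha\zeta|^2+c_0\|\nabla^s\zeta\|^2\le C\|\nabla^{s+1}\phi\|^2+C\cD_{s-1}+C\mathcal R .
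\end{equation}
Add a large multiple $L_1$ of \eqref{h1} to \eqref{h2}. To conclude, use
\[
\cD\le C\big(\|\nabla^s\zeta\|^2+\|\nabla^{s+1}\phi\|^2+\cD_{s-1}\big)
\]
and the interpolation inequality $\cD_{s-1}\le\eta\cD+C_\eta(\|\vr\|^2+\|\nabla\phi\|^2)$, with $\eta$ small.
\end{proof}

\section{Approximate solutions}\label{appB}

We prove Lemma \ref{approx} by matched asymptotic expansions, following the scheme of \cite{GX,GW,GMWZ1}. The only outside input is the following classical fact; see \cite{Ik}, and \cite{MT} for its use in potential flow.

\medskip
\noindent\emph{Consider a second-order wave equation with smooth coefficients in a region with compact time slices and smooth timelike lateral boundary. Impose $\partial_*\Phi-\beta V\Phi+b_1\Phi=f$ on that boundary, where $\partial_*$ is the inward conormal derivative, $V$ is a future-directed timelike field tangent to the boundary, and $\beta>0$ and $b_1$ are smooth. Then smooth interior and boundary data vanishing in the past determine a smooth solution vanishing in the past.}

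\medskip
\noindent\textbf{Step 1: the expansions.}
Near $\Sigma$ use normal coordinates $(\sigma,\ell)$, $\sigma\in\Sigma$. Write $\partial_t=\ell_t\partial_\ell+Z$ and $\nabla=(\nabla\ell)\partial_\ell+\nabla_\Sigma$, where $Z$ and $\nabla_\Sigma$ are tangent to the level sets of $\ell$. With $U=\ell_t+\Phi_\ell$, system \eqref{pot} reads
\begin{equation}\label{normal}
\begin{aligned}
(\rho U)_\ell+Z\rho+\nabla_\Sigma\Phi\cdot\nabla_\Sigma\rho+\rho\big(\Phi_\ell\Delta\ell+\Delta_\Sigma\Phi\big)&=0,\\
\tfrac12U^2-\tfrac12\ell_t^2+Z\Phi+\tfrac12|\nabla_\Sigma\Phi|^2+h(\rho)&=\delta\nu(\rho)\big(U_\ell+\Phi_\ell\Delta\ell+\Delta_\Sigma\Phi\big).
\end{aligned}
\end{equation}
Let $V=Z+\nabla_\Sigma\Phi^0\cdot\nabla_\Sigma$ on $\Sigma$.

We seek outer expansions $\sum\delta^j(\rho^j,\Phi^j)$ in $\mathcal O_\pm$, and inner expansions
\[
\rho\sim\sum_{j\ge0}\delta^jR_j(\sigma,z),\qquad
\Phi\sim\Phi^0|_\Sigma+\sum_{j\ge0}\delta^{j+1}F_j(\sigma,z),\qquad z=\ell/\delta .
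\]
A prime now denotes $\partial_z$. Put $U_0=\ell_t+F_0'$, and $U_j=F_j'$ for $j\ge1$. The expansions \emph{match} if
\[
R_j-\sum_{i\le j}\frac{z^i}{i!}\partial_\ell^i\rho^{j-i}_\pm\Big|_\Sigma,\qquad
F_j-\sum_{i\le j+1}\frac{z^i}{i!}\partial_\ell^i\Phi^{j+1-i}_\pm\Big|_\Sigma
\]
decay exponentially, with all derivatives, as $z\to\pm\infty$.

The second equation of \eqref{normal} at $\delta=0$ and $[\Phi^0]=0$ give $[\frac12\tau^2+h]=0$. With \eqref{RH}, this shows that the states on the two sides of $\Sigma$ are joined by a profile, and that $\tau_->c_-$ and $\tau_+<c_+$. At leading order, $(R_0,U_0)$ is this profile, evaluated at $z+\psi(\sigma)$ for a function $\psi$ still to be chosen. At order $j\ge1$ the inner equations are
\begin{equation}\label{inner}
(R_0U_j+U_0R_j)'=f_j,\qquad
U_0U_j+a_*R_j-\nu(R_0)U_j'=g_j ,
\end{equation}
where $a_*=h'(R_0)-\nu'(R_0)U_0'$. The functions $f_j,g_j$ depend only on the $R_i,F_i$ with $i<j$, and $f_j$ involves $F_{j-1}$ only through $U_{j-1}$.

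\medskip
\noindent\textbf{Step 2: the induction.}
Suppose that the outer terms of order less than $j$ and the inner terms of order less than $j-1$ are known and match. Suppose also that $(R_{j-1},U_{j-1})$ is known and matches, up to a free function $\psi$ on $\Sigma$. For $j=1$, $\psi$ is the translation above. For $j\ge2$, it enters by addition of $\psi\,(R_0',U_0')$. Below, ``known'' means smooth and independent of $\psi$ and $(\rho^j,\Phi^j)$.

The antiderivative $F_{j-1}$ can be matched at both ends if and only if
\begin{equation}\label{j1}
[\Phi^j]=[\tau]\psi+\text{known}.
\end{equation}
The outer series solve \eqref{normal} formally. So the polynomial parts of $f_j$ at $\pm\infty$ are the derivatives of those required of $R_0U_j+U_0R_j$, and only the constant terms need attention.

By \eqref{normal}, the only term of $f_j$ containing derivatives of $\psi$ is $-R_0'V\psi$. The products $(R_iU_{j-i})'$, $0<i<j$, are exact derivatives, and the parts of them that depend on $\psi$ integrate to zero. The other terms contribute an affine function of $\psi$ to the integral. Thus $R_0U_j+U_0R_j$ can be matched at both ends if and only if
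\begin{equation}\label{j2}
[\rho^0\partial_\ell\Phi^j+\tau\rho^j]+[\rho^0]V\psi+b_0\psi=\text{known},
\end{equation}
where $b_0$ is a known function.

With $D^0=\partial_t+\nabla\Phi^0\cdot\nabla$, the outer Bernoulli equation gives
\[
\rho^j=-\rho^0c^{-2}D^0\Phi^j+\text{known}.
\]
The outer mass equation then becomes an inhomogeneous acoustic wave equation for $\Phi^j$. In $\mathcal O_-$ we solve it without boundary condition, after extending coefficients and data across $\Sigma$. Eliminating $\psi$ by \eqref{j1}, we turn \eqref{j2} into a boundary condition in $\mathcal O_+$:
\[
\Big(\partial_\ell-\frac\tau{c^2}D^0\Big)\Phi^j_+-\beta V\Phi^j_++b_1\Phi^j_+=\text{known},\qquad
\beta=-\frac{[\rho^0]}{\rho^0_+[\tau]}>0 .
\]
The first operator is the inward conormal derivative. Since $\tau_+<c_+$, the boundary and the field $V=D^0-\tau\partial_\ell$ are timelike. The fact quoted above therefore applies.

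To have data vanishing in the past, we multiply them by a cutoff in $t$ which vanishes near $t=-2^{1-j}$ and equals $1$ for $t\ge-2^{-j}$. This determines $(\rho^j,\Phi^j)$, $\psi$, $F_{j-1}$ and $R_0U_j+U_0R_j$ for $t\ge-2^{-j}$.

Eliminating $R_j$, the second equation of \eqref{inner} becomes a scalar linear ODE $U_j'=k(\sigma,z)U_j+\text{source}$. Its coefficient tends to
\[
k_\pm=\frac{\tau_\pm^2-c_\pm^2}{\nu_\pm\tau_\pm},\qquad k_->0>k_+ .
\]
At each end, the required polynomial solves this ODE up to an exponentially small error. By the signs of $k_\pm$, every solution therefore matches at both ends. The homogeneous solutions are the multiples of $(R_0',U_0')$. This completes the induction.

\medskip
\noindent\textbf{Step 3: gluing.}
Truncate the expansions at order $J$. Glue them with a cutoff $\chi(\ell/\sqrt\delta)$, using the inner one for $|\ell|\le\sqrt\delta$ and the outer one for $|\ell|\ge2\sqrt\delta$. We have $R_j=O((1+|z|)^j)$ and $F_j=O((1+|z|)^{j+1})$. By matching and Taylor's formula, the residuals of both equations are $O(\delta^{J/2-2})$, together with all their derivatives in the rescaled variables.

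We next make the mass equation exact. Subtract a function of $t$ from $\rho^a$, so that the mass residual $r_1$ has mean zero. Then add to $\Phi^a$ the mean-zero solution $w$ of $\dv(\rho^a\nabla w)=-r_1$. In any fixed $C^k$ norm, these corrections and the passage to the $H^s$ norm on the large torus lose a number of powers of $\delta$ that is independent of $J$. For $J$ large the corrections are therefore negligible, and $\|r\|_{H^s}\le C\delta^3$. Property (i) follows from matching.

It remains to check (H1)--(H3) in the rescaled variables. Let $\eps_0=-U_0'$ for $|\ell|\le2\sqrt\delta$, and $\eps_0=0$ elsewhere. The bounds on $\br$, $\bu$ and their derivatives are clear. Rescaled derivatives of the outer terms, tangential derivatives, and derivatives of the higher inner terms are all $O(\delta)$. Also $(1+|z|)\eps_0$ is bounded. Hence, up to errors $O(\delta)$,
\[
\begin{gathered}
\eps=\eps_0,\qquad\nabla\bu=-\eps_0\nabla\ell\otimes\nabla\ell,\qquad\nabla\br=\frac{R_0\eps_0}{U_0}\nabla\ell,\\
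\nabla H=U_0\eps_0\nabla\ell,\qquad DH=U_0^2\eps_0 .
\end{gathered}
\]
This gives the bounds on $n$ in (H1), and (H2). Inserting these relations in \eqref{Q}, we find
\[
2Q\ge\bn e^2+\eps_0\Big(|X|^2+(X\cdot\nabla\ell+U_0\vt)^2\Big)-C\delta(|X|^2+\vt^2).
\]
Since $U_0\ge\min_\Sigma\tau_+>0$, (H3) follows. \qed

\end{document}
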